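\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\colim}{\operatorname*{colim}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title[Coniveau with finite coefficients]{Coniveau with finite coefficients on powers of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe which classes in the middle cohomology, with finite coefficients,
of high powers of a complex abelian variety are supported on a divisor. They
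are cut out by a set of Lagrangian subspaces of the Tate module. We determine
this set for very general principally polarized abelian varieties and
Jacobians, and relate it to ordinary reduction.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{BE}, Bloch and Esnault used $p$-adic Hodge theory to study the subgroup
$N^1H^i(X,\Z/p)$ of those cohomology classes of a smooth projective variety
which are supported on a divisor. For an abelian variety with ordinary reduction
at $p$, they showed that it is a proper subgroup for all $i\leq \dim X$.
Farb, Kisin and Wolfson \cite{FKW} proved that $N^1$ has codimension at least
$h^{0,i}$ if $X$ has unramified good reduction and $i<p-2$. For generic abelian
varieties and generic products of elliptic curves, non-vanishing results are due
to Bogomolov \cite{Bo} and Gabber \cite{CT}. Bounds of this kind are the basis for
the examples of Chow groups which are infinite modulo $p$ \cite{Sch,To,Sc}.

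All these results say that certain classes survive at the generic point. They
leave open the problem of saying which classes do, that is, of calculating the
quotient $H^i/N^1$, which Bogomolov calls stable cohomology. With rational
coefficients the answer is predicted by the generalized Hodge conjecture
\cite{Gr}, and it is known for powers of a very general abelian variety, see
\cite[Thm. 2.11]{Vi}. With finite coefficients we know of no conjectural answer
over $\C$. (Over finite fields, there are vanishing theorems in degree $3$ by
Scavia and Suzuki \cite{SS}.) In this paper we solve the problem for the middle
cohomology of high powers of abelian varieties. The answer is quite different
from the rational one.

Let $A$ be a complex abelian variety of dimension $g\geq 1$, let $p$ be any prime,
and let $T_pA=H_1(A,\Z_p)$. A class $\alpha\in H^{gn}(A^n,\Z/p^m)$ is an
alternating form of degree $gn$ on $(T_pA)^n$. If $L\subseteq T_pA$ is a direct
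summand of rank $g$, we say that \emph{$\alpha$ vanishes on $L$} if its restriction
to $L^n$ is zero. We call $L$ a \emph{stable Lagrangian} if it is isotropic for
every polarization and stable under $\End(A)$.

\begin{theorem}\label{main}
There is a closed set $\Sigma_p(A)$ of stable Lagrangians with the following
property. For every $m$ and all sufficiently large $n$, a class in
$H^{gn}(A^n,\Z/p^m)$ is supported on a divisor if and only if it vanishes on every
$L\in\Sigma_p(A)$.
\end{theorem}

\begin{cor}\label{bounded}
a) For every $A$ and every integer $N\geq 1$, the order of the group
$H^{gn}(A^n,\Z/N)/N^1$ is bounded independently of $n$.

b) If $T_pA$ has no stable Lagrangian, then for every $m$ and all sufficiently
large $n$, all of $H^{gn}(A^n,\Z/p^m)$ is supported on a divisor.
\end{cor}

In contrast, $H^{gn}(A^n,\Q)/N^1$ is never zero, and its dimension is unbounded
unless $A$ has complex multiplication. Part b) applies for example to all
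abelian surfaces with multiplication by a quaternion algebra ramified at $p$.
At the other extreme we have:

\begin{theorem}\label{general}
Let $A$ be a very general principally polarized abelian variety, or the Jacobian
of a very general curve. Then $\Sigma_p(A)$ consists of all Lagrangian direct
summands of $T_pA$. In particular, for large $n$,
$$\dim_{\F_p} H^{gn}(A^n,\Z/p)/N^1=(p+1)(p^2+1)\cdots(p^g+1).$$
\end{theorem}

We also obtain a converse to the theorem of Bloch and Esnault.

\begin{theorem}\label{cm}
Let $A$ have complex multiplication, and assume the generalized Hodge conjecture
for the powers of $A$. Then $N^1H^{gn}(A^n,\Z/p)\neq H^{gn}(A^n,\Z/p)$ for all $n$
if and only if $A$ has ordinary reduction at some place above $p$.
\end{theorem}

A proof of the hypothesis for all abelian varieties with complex multiplication
has been announced in \cite{OAI}. All other results of this paper are
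unconditional. We do not treat cohomology below the middle degree, and we do
not determine $\Sigma_p(A)$ for every $A$.

The proof of Theorem \ref{main} has three steps. We first show that the images of
the groups $H^{gn}(A^n,\Z)$ at the generic points form a quotient of the
homogeneous coordinate ring of a Grassmannian. We then apply Voevodsky's operation
$P^1$ on the simplicial classifying scheme of $A$, and find that the affine
coordinates of the Grassmannian satisfy $t^p\equiv t \bmod p$ at the generic point.
Finally we use isogenies to show that every integer-valued polynomial in these
coordinates is $p$-integral there.

The idea that Steenrod operations force a subspace to be defined over $\F_p$
is due to Serre \cite{Se} and Quillen \cite{Qu} in the cohomology of groups. The
use of motivic operations on simplicial schemes to obtain relations in Galois
cohomology goes back to Voevodsky \cite{V2}.

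\section{Cohomology at the generic point}
For a smooth connected complex variety $X$ and a ring $\Lambda$, let
$$H^i(\eta_X,\Lambda)=\colim_U H^i(U(\C),\Lambda),$$
where $U$ runs through the non-empty Zariski open subsets. For $\Lambda=\Z/N$ this
is the Galois cohomology of $\C(X)$. By definition, $N^1H^i(X,\Lambda)$ is the
kernel of $H^i(X,\Lambda)\to H^i(\eta_X,\Lambda)$. The groups $H^i(\eta_X,\Lambda)$
have cup products and cross products, and are contravariant for dominant maps.
Since we can take $U$ to be affine,
\begin{equation}\label{cd}
H^i(\eta_X,\Lambda)=0\quad\text{for } i>\dim X.
\end{equation}
By the coefficient sequence, $H^i(\eta_X,\Z)/N$ injects into $H^i(\eta_X,\Z/N)$.

Let $\HH^q$ be the Zariski sheaf associated to $U\mapsto H^q(U(\C),\Z/p)$ on
smooth complex varieties. It is zero on varieties of dimension less than $q$, and
$H^0(X,\HH^q)$ injects into $H^q(\eta_X,\Z/p)$ by Bloch and Ogus \cite{BO}.
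Let $\Z/p(q)$ be the motivic complex, and let $\tau\in H^0(\C,\Z/p(1))$ be the class
of a primitive $p$th root of unity. We need the following consequences of the
norm residue theorem of Rost and Voevodsky \cite{V2,V3}.

\begin{theorem}\label{BK}
a) The groups $H^i(\eta_X,\Z)$ are torsion free.

b) Let $X'\to X$ be the connected cyclic \'etale cover of degree $p$ defined by a
non-zero class $w\in H^1(X,\Z/p)$. Then the kernel of
$H^i(\eta_X,\Z/p)\to H^i(\eta_{X'},\Z/p)$ is $w\cup H^{i-1}(\eta_X,\Z/p)$.

c) We have $H^q(X,\Z/p(q))\cong H^q(X,\Z/p)$. For $q\geq1$ there are distinguished
triangles of complexes of Zariski sheaves on smooth complex varieties
$$\Z/p(q-1)\xrightarrow{\ \tau\ }\Z/p(q)\longrightarrow \HH^q[-q],$$
and the maps $\Z/p(q)\to\HH^q[-q]$ are compatible with products.
\end{theorem}

\begin{proof}
a) is \cite[Thm. 3.1]{CTV}. For a field without extensions of degree prime to $p$,
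b) is \cite[Prop. 5.2]{V2}, and the general case follows by taking norms.
Part c) restates the Beilinson--Lichtenbaum conjecture, which follows from the norm
residue theorem by \cite{SV,GL}.
\end{proof}

The next theorem is \cite[\S 9]{V1}.

\begin{theorem}\label{steenrod}
On the motivic cohomology of smooth simplicial schemes there is a natural additive
operation
$$P^1:H^i(X_\bullet,\Z/p(q))\to H^{i+2p-2}(X_\bullet,\Z/p(q+p-1)),$$
and $P^1c=c^p$ for $c\in H^2(X_\bullet,\Z/p(1))$. It is a derivation for odd $p$.
For $p=2$ we have $P^1(xy)=P^1(x)y+xP^1(y)+\tau\beta(x)\beta(y)$, where $\beta$ is
the Bockstein homomorphism.
\end{theorem}

Since $H^i(\C,\Z/p(q))=0$ for $i\neq0$, we have $P^1\tau=\beta\tau=0$. Hence $P^1$
commutes with multiplication by $\tau$.

\section{The Pl\"ucker ring}
Let $H=H^1(A,\Z)$, so that $H^*(A^n,\Z)=\bigwedge^*(H\otimes\Z^n)$. Let $\Gr$ be
the Grassmannian over $\Z$ of direct summands of rank $g$ of $H_1(A,\Z)$. Its
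homogeneous coordinate ring $S=\bigoplus_n\Gamma(\Gr,\mathcal O(n))$ is generated
by $S_1=\bigwedge^gH$. Restricting a form to the $n$th power of the universal
subbundle gives maps
$$\theta:H^{gn}(A^n,\Z)\to S_n$$
with $\theta(\alpha\times\alpha')=\theta(\alpha)\theta(\alpha')$. They are
surjective, because $\theta$ is the identity for $n=1$.

Given a basis $v_1,\dots,v_g,w_1,\dots,w_g$ of $H$, we put
$y=v_1\wedge\dots\wedge v_g$, and we let $y_{jk}$ be the product obtained from $y$
by replacing $v_j$ with $w_k$. The degree zero part of $S[y^{-1}]$ is the
polynomial ring $\Z[t]$ in the $g^2$ variables $t_{jk}=y_{jk}/y$.

\begin{lemma}\label{plucker}
a) The kernel of $\theta$ is contained in $N^1H^{gn}(A^n,\Z)$.

b) In $H^{g+1}(\eta_{A\times A},\Z)$ we have
$w_k\times y=\sum_{j}v_j\times y_{jk}$.
\end{lemma}

\begin{proof}
By Theorem \ref{BK} a), we can work with rational coefficients. The subspace
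$N^1H^*(A^n,\Q)$ is stable under the isogenies given by integral $n\times n$
matrices of non-zero determinant, hence it is a representation of $\GL_n$. The
weight spaces of $H^*(A^n,\Q)$ for the diagonal torus are the K\"unneth components.

a) A K\"unneth component of multidegree $(d_1,\dots,d_n)$ lies in $N^1$ as soon as
some $d_j>g$, by \eqref{cd}. Thus $(g,\dots,g)$ is the only weight of
$H^{gn}(A^n,\Q)/N^1$, and $N^1$ contains all isotypic components except the one of
type $\det^g$. By the Cauchy formula
$\bigwedge(H_\Q\otimes\Q^n)=\bigoplus_\lambda
\mathbb S_\lambda H_\Q\otimes \mathbb S_{\lambda'}\Q^n$, this last component is an
irreducible representation of $\GL(H_\Q)$. The map $\theta$ is non-zero and
equivariant for $\GL(H_\Q)\times\GL_n$, where $\GL_n$ acts on $S_n\otimes\Q$ by
$\det^g$. So its kernel is the sum of the other isotypic components.

b) The class $w_k\wedge y\in H^{g+1}(A)$ lies in $N^1$ by \eqref{cd}. Hence so do its
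pull-back under the addition map $A\times A\to A$, and all K\"unneth components of
this pull-back. The component of bidegree $(1,g)$ is
$w_k\times y-\sum_jv_j\times y_{jk}$.
\end{proof}

The cross product makes $\G=\bigoplus_nH^{gn}(\eta_{A^n},\Z)$ into a torsion free
associative graded ring. By the lemma, restriction to the generic point induces a
ring homomorphism
$$\rho:S\to\G .$$
Let $R\subseteq\G$ be the subring of elements which have a non-zero integer
multiple in $\rho(S)$. It is commutative and graded, and $R\cap p^m\G=p^mR$. We
write $R_y$ for the degree zero part of $R[\rho(y)^{-1}]$. This is a torsion free
$\Z[t]$-algebra. We often omit $\rho$ from the notation.

\section{The operation $P^1$ on $BA$}

\begin{prop}\label{frob}
Let $Y$ be a smooth connected variety of dimension $d$. Let $u_i\in H^1(A,\Z/p)$
and $b_i\in H^d(\eta_Y,\Z/p)$ be finitely many classes such that
$$\sum_iu_i\times b_i=0\quad\text{in } H^{d+1}(\eta_{A\times Y},\Z/p).$$
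If $a\in H^{g-1}(A,\Z/p)$ is a product of $g-1$ classes of degree one, then
$$\sum_i(a\cup u_i)^{\times p}\times b_i=0\quad\text{in }
H^{gp+d}(\eta_{A^p\times Y},\Z/p).$$
\end{prop}

\begin{proof}
Let $BA$ be the nerve of the group $A$, and let $X_\bullet=BA\times Y$. Thus
$X_r=A^r\times Y$. Among the face maps $\partial_j:X_r\to X_{r-1}$, the two outer
ones omit the first and the last factor $A$, and for $0<j<r$ the map $\partial_j$
adds the $j$th and the $(j+1)$st coordinate. The face maps are dominant, so the
generic points of the $X_r$ form a semi-simplicial scheme. The cohomology of
$\HH^q$ on it is the cohomology of the complex
$$M(q):\quad H^q(\eta_{X_0},\Z/p)\to H^q(\eta_{X_1},\Z/p)\to
H^q(\eta_{X_2},\Z/p)\to\cdots$$
with differential $\sum_j(-1)^j\partial_j^*$. Consider the composition
$$e:H^{q+r}(X_\bullet,\Z/p(q))\to H^r_\Zar(X_\bullet,\HH^q)\to H^r(M(q)).$$
By Theorem \ref{BK} c), it vanishes on multiples of $\tau$ and is multiplicative.
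The product on the right is the Alexander--Whitney product. Up to a sign depending
only on the degrees, it is the cup product of the pull-backs along the two maps
$X_{r+r'}\to X_r$ and $X_{r+r'}\to X_{r'}$ which keep the first $r$, respectively
the last $r'$, factors $A$.

We first lift $u_i$ and $b_i$ to motivic cohomology. The sheaf $\HH^1$ is zero on a
point, hence $H^1_\Zar(BA,\HH^1)$ is the kernel of
$$\partial_0^*-\partial_1^*+\partial_2^*:H^0(A,\HH^1)\to H^0(A^2,\HH^1).$$
This kernel contains $u_i$, because classes of degree one on $A$ are primitive.
Since the schemes $A^r$ are irreducible, the constant Zariski sheaf $\Z/p(0)$ has
no higher cohomology on $BA$. By the triangle for $q=1$, the class $u_i$ therefore
lifts to a class $c_i\in H^2(BA,\Z/p(1))$.

After shrinking $Y$, the class $b_i$ comes from $H^d(Y,\Z/p(d))$. The classes
$\beta b_i$ and $P^1b_i$ have degree larger than their weight, so they vanish at the
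generic point. Shrinking $Y$ again, we can assume that they are zero.

Now let
$$\kappa=\sum_ic_i\,b_i\in H^{d+2}(X_\bullet,\Z/p(d+1)).$$
The sheaf $\HH^{d+1}$ is zero on $X_0=Y$, so there are injections
$$H^1_\Zar(X_\bullet,\HH^{d+1})\subseteq H^0(X_1,\HH^{d+1})\subseteq
H^{d+1}(\eta_{A\times Y},\Z/p).$$
The image of $\kappa$ in the last group is $e(\kappa)=\pm\sum_iu_i\times b_i=0$.
By the triangle for $q=d+1$ we can write $\kappa=\tau\kappa'$. Theorem
\ref{steenrod} gives
$$\sum_ic_i^p\,b_i=P^1\kappa=\tau P^1\kappa'\quad\text{in }
H^{d+2p}(X_\bullet,\Z/p(d+p)).$$
Applying $e$, we find a class $z\in H^{d+p}(\eta_{X_{p-1}},\Z/p)$ with
\begin{equation}\label{cobound}
\sum_iu_i^{\times p}\times b_i=\sum_{j=0}^p(-1)^j\partial_j^*z .
\end{equation}

Let $a_l$ be the pull-back of $a$ from the $l$th factor $A$. It remains to show
that the cup product with $a_1\cdots a_p$ kills each term on the right of
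\eqref{cobound}, because it takes the left hand side to the class in the
proposition, up to sign. The class $z'=a_1\cdots a_{p-1}z$ has degree
$$(p-1)(g-1)+d+p=\dim X_{p-1}+1,$$
hence $z'=0$ by \eqref{cd}. For $j=0$ and $j=p$, the class
$a_1\cdots a_p\,\partial_j^*z$ is visibly a multiple of $\partial_j^*z'$.

Let $0<j<p$. If $v$ is one of the factors of $a$, then $\partial_j^*$ takes the
pull-back of $v$ from the $j$th factor to the sum of its pull-backs from the $j$th
and $(j+1)$st factors. The second summand is killed by $a_{j+1}$, since
$H^*(A,\Z/p)$ is an exterior algebra (also for $p=2$). Hence
$a_{j+1}\,\partial_j^*a_j=a_{j+1}a_j$, and
$$a_1\cdots a_p\,\partial_j^*z=\pm a_{j+1}\,\partial_j^*z'=0.\qedhere$$
\end{proof}

\begin{cor}\label{fermat}
We have $y_{jk}^py-y^py_{jk}\in pR$. In particular, $t_{jk}^p-t_{jk}\in pR_y$.
\end{cor}

\begin{proof}
Apply the proposition to $Y=A$, to the relation of Lemma \ref{plucker} b), and to
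the product $a$ of the $v_i$ with $i\neq j$. We have $a\cup v_i=0$ for $i\neq j$,
and there is a sign $\epsilon$ with $a\cup v_j=\epsilon y$ and
$a\cup w_k=\epsilon y_{jk}$.
\end{proof}

\section{Isogenies and integer-valued polynomials}
Let $\pi:A'\to A$ be the isogeny such that $H^1(A',\Z)\subseteq H\otimes\Q$ has the
basis $v_1,\dots,v_g,w_1/p,\dots,w_g/p$. We mark the objects associated to $A'$ and
this basis with a prime. Then $\pi^*y=y'$, and pull-back gives a ring homomorphism
$$\pi^*:R_y\to R'_{y'},\qquad \pi^*t_{jk}=p\,t'_{jk}.$$
Let $s=\prod_{j,k}(1-t_{jk}^{p-1})\in\Z[t]$, so that $\pi^*s\equiv1\bmod p$.

\begin{lemma}\label{isogeny}
If $h\in R_y$ and $\pi^*h\in p^mR'_{y'}$, then $s^Nh\in p^mR_y$ for some $N$.
\end{lemma}

\begin{proof}
The claim is that $R_y[s^{-1}]\to R'_{y'}[s^{-1}]$ is injective modulo $p^m$.
Both rings are torsion free, so it suffices to treat the case $m=1$.

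Let $\sigma_0=\prod_{j,k}(y^{p-1}-y_{jk}^{p-1})$, and let $r$ be the degree of
$\sigma=y^2\sigma_0\in S$. By Corollary \ref{fermat} we have
$y_{jk}y\sigma_0\in pR$. Lemma \ref{plucker} b) then gives
\begin{equation}\label{kill}
w_k\times\sigma=\sum_jv_j\times y_{jk}y\sigma_0=0\quad\text{in }
H^*(\eta_{A\times A^r},\Z/p).
\end{equation}

Write $h=z/y^n$ with $z\in R_n$. After multiplying numerator and denominator by a
power of $y$, we can assume that $z$ maps to zero in $H^{gn}(\eta_{A'^n},\Z/p)$.
Dividing the $gn$ copies of the $w_k$ by $p$ one at a time, we factor $A'^n\to A^n$
as a tower
$$A'^n=B_{gn}\to\dots\to B_1\to B_0=A^n .$$
Each step is a connected cyclic cover of degree $p$, defined by the pull-back of
some $w_k$ from one of the factors of $A^n$.

We claim that $z\times\sigma^i$ vanishes modulo $p$ at the generic point of
$B_{gn-i}\times A^{ri}$ for $0\leq i\leq gn$. This is true for $i=0$. Assume that it
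is true for some $i<gn$. By Theorem \ref{BK} b), at the generic point of
$B_{gn-i-1}\times A^{ri}$ the class $z\times\sigma^i$ is, modulo $p$, a multiple of
the pull-back of some $w_k$. Its cross product with $\sigma$ is then zero by
\eqref{kill}, which is the claim for $i+1$.

For $i=gn$ we obtain $z\sigma^{gn}\in R\cap p\G=pR$, that is, $s^{gn}h\in pR_y$.
\end{proof}

\begin{theorem}\label{integer}
If $f\in\Z[t]$ takes values in $p^m\Z$ on $\Z^{g^2}$, then the image of $f$ in $R_y$
is divisible by $p^m$.
\end{theorem}

\begin{proof}
We use induction on $m$, for all abelian varieties and all bases at once. The case
$m=0$ is trivial. For $m\geq1$ the constant term of $f$ is divisible by $p$, so
$f(pt')=pf'(t')$ with $f'\in\Z[t']$, and $f'$ takes values in $p^{m-1}\Z$. By the
induction hypothesis for $A'$, we have $\pi^*f\in p^mR'_{y'}$. Lemma \ref{isogeny}
shows that the image of $f$ in $R_y/p^m$ is killed by a power of $s(t)$.

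For $\xi\in\Z^{g^2}$, replacing $w_k$ by $w_k-\sum_j\xi_{jk}v_j$ does not change $y$
or $R_y$, and replaces $t$ by $t-\xi$. So the image of $f$ is also killed by a power
of $s(t-\xi)$. If $\xi$ runs through representatives of $\F_p^{g^2}$, then
$\sum_\xi s(t-\xi)=1$ in $\F_p[t]$. Hence any powers of the $s(t-\xi)$ generate the
unit ideal of $(\Z/p^m)[t]$, and the image of $f$ in $R_y/p^m$ is zero.
\end{proof}

\section{The set $\Sigma_p(A)$}
Consider the homogeneous ideals $\mathfrak n_m=\rho^{-1}(p^mR)$ of $S$. A class
$\alpha\in H^{gn}(A^n,\Z)$ is supported on a divisor modulo $p^m$ if and only if
$\theta(\alpha)\in\mathfrak n_m$. It vanishes modulo $p^m$ on $L\in\Gr(\Z_p)$ if and
only if the section $\theta(\alpha)$ does. We define
$$\Sigma_p(A)=\{L\in\Gr(\Z_p)\mid F(L)\equiv0\bmod p^m\text{ for all $m$ and all
homogeneous }F\in\mathfrak n_m\}.$$
This is a closed subset of $\Gr(\Z_p)$, and the ``only if'' part of Theorem
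\ref{main} holds for all $n$ by definition.

\begin{lemma}\label{lagr}
Every $L\in\Sigma_p(A)$ is a stable Lagrangian.
\end{lemma}

\begin{proof}
Let $D\in H^2(A^2,\Z)$ be the class of a divisor. For every
$\gamma\in H^{2g-2}(A^2,\Z)$, the class $D\cup\gamma$ is supported on a divisor,
hence restricts to zero on $L^2$. The restrictions of the classes $\gamma$ span the
forms of degree $2g-2$ on $L^2$, so $D$ restricts to zero on $L^2$.

Let $\psi$ be a polarization and $\varphi\in\End(A)$. Take for $D$ the pull-back of
$\psi$ along $(x,x')\mapsto\varphi x+x'$. We get $\psi(L,L)=0$ and
$\psi(\varphi L,L)=0$. Since $L$ is a direct summand of rank $g$, it is its own
orthogonal complement, hence $\varphi L\subseteq L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathfrak i_m\supseteq\mathfrak n_m$ be the homogeneous ideal of sections which
vanish modulo $p^m$ on $\Sigma_p(A)$. We have to show that the finitely generated
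graded $S$-module $\mathfrak i_m/\mathfrak n_m$ is zero in large degrees. The ring
$S$ is generated by the Pl\"ucker coordinates of a basis of $H$, so it suffices to
show that each homogeneous element of this module is killed by a power of each such
coordinate $y$. Identify the set of $L$ for which $y(L)$ is a unit with
$\Z_p^{g^2}$ by means of the $t_{jk}$. We are reduced to the following statement:
\begin{equation}\label{chart}
\text{if $f\in\Z[t]$ vanishes modulo $p^m$ on $\Sigma_p(A)\cap\Z_p^{g^2}$, then
$f\in p^mR_y$.}
\end{equation}

Let $I$ be the ring of polynomials in $\Z[1/p][t]$ which take integer values on
$\Z^{g^2}$. By Theorem \ref{integer} and because $R_y$ is torsion free, the map
$\Z[t]\to R_y$ extends to a ring homomorphism $I\to R_y$. Evaluation identifies
$I/p^m$ with the ring $C(\Z_p^{g^2},\Z/p^m)$ of locally constant functions. Indeed,
injectivity is clear from the definition of $I$. Surjectivity follows from Mahler's
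expansion, since every product of binomial polynomials has a multiple prime to $p$
in $I$. We obtain compatible ring homomorphisms
$$\phi_m:C(\Z_p^{g^2},\Z/p^m)\to R_y/p^m .$$
For a compact open subset $U\subseteq\Z_p^{g^2}$ with characteristic function $1_U$,
the element $\phi_m(1_U)$ is an idempotent. If $\phi_1(1_U)=0$, then it is also
nilpotent, hence zero for all $m$. In this case we call $U$ negligible.

Every $L\in\Z_p^{g^2}$ outside $\Sigma_p(A)$ has a negligible neighborhood. To see
this, choose $k$ and $F\in\mathfrak n_k$ of degree $n$ with $F(L)\not\equiv0\bmod p^k$.
On a compact open neighborhood $U$ of $L$, the function $F/y^n$ is constant modulo
$p^k$, equal to $p^j$ times a unit with $j<k$. From $\phi_k(F/y^n)=0$ we get
$p^j\phi_k(1_U)=0$ in $R_y/p^k$. As $R_y$ is torsion free, this implies
$\phi_1(1_U)=0$.

Now let $f$ be as in \eqref{chart}. The set $U$ on which $f\not\equiv0\bmod p^m$ is
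compact, open and disjoint from $\Sigma_p(A)$. It is covered by finitely many
negligible sets, hence negligible, and $\phi_m(f)=\phi_m(f)\phi_m(1_U)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bounded}]
a) We can assume that $N=p^m$. Whether a class vanishes on $L$ depends only on the
image of $L$ in the finite set $\Gr(\Z/p^m)$. So for large $n$, the group
$H^{gn}(A^n,\Z/p^m)/N^1$ embeds into a product of copies of $\Z/p^m$ indexed by a
subset of $\Gr(\Z/p^m)$.

b) In this case $\Sigma_p(A)$ is empty.
\end{proof}

\section{Comparison to Hodge theory, Examples}
We say that $A$ has ordinary reduction at a place above $p$ if, for some
isomorphism $\C\cong\bar\Q_p$, it comes from an abelian variety with good ordinary
reduction over a finite extension of $\Q_p$. For a smooth projective variety $X$
with good ordinary reduction $X_0$, Bloch and Esnault prove that
$N^1H^i(X,\Z/p)\neq H^i(X,\Z/p)$, provided that $X_0$ has torsion free crystalline
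cohomology and $H^0(X_0,\Omega^i)\neq0$ \cite[Thm. 1.2]{BE}. The last two
conditions hold for an abelian variety of dimension $i$. Applying this to $X=A^n$
and using Theorem \ref{main}, we get:

\begin{prop}\label{ordinary}
If $A$ has ordinary reduction at a place above $p$, then
$N^1H^{gn}(A^n,\Z/p)\neq H^{gn}(A^n,\Z/p)$ for all $n$, and $\Sigma_p(A)$ is not empty.
\end{prop}

\begin{proof}[Proof of Theorem \ref{general}]
We can assume that $A$ is a geometric generic fiber of the universal family over
the moduli space over $\Q$ of principally polarized abelian varieties, respectively
of curves of genus $g\geq2$, with a level structure of order at least $3$ and prime
to $p$. This space has a smooth model at $p$, whose special fiber contains ordinary
points; see \cite{Ko} for curves. An ordinary point over a finite field has a lift
to the Witt vectors which lies on no proper subvariety defined over $\Q$. Hence $A$
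has ordinary reduction at a place above $p$, and $\Sigma_p(A)$ is not empty.

The automorphisms of $\C$ over the function field of the moduli space act on the
\'etale cohomology of the $A^n$ and preserve $N^1$, so they preserve $\Sigma_p(A)$.
The monodromy group of the family is a principal congruence subgroup of
$\Sp_{2g}(\Z)$ of level prime to $p$. Hence these automorphisms act on $T_pA$
through a group containing $\Sp_{2g}(\Z_p)$, which is transitive on Lagrangian
direct summands. Together with Lemma \ref{lagr}, this gives the first statement.

There are $\prod_{i=1}^g(p^i+1)$ Lagrangian subspaces of $\F_p^{2g}$. All of them
lift to $\Z_p$, and for large $n$ they impose independent conditions on $S_n/p$.
\end{proof}

Let $x\in\Gr(\C)$ be the subspace of type $(-1,0)$ of $H_1(A,\C)$. Let
$Z\subseteq\Gr_\Q$ be the smallest reduced closed subscheme which contains $x$ and
is stable under the Mumford--Tate group of $A$.

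\begin{lemma}\label{hodge}
a) The classes $\alpha\in H^{gn}(A^n,\Q)$ such that $\theta(\alpha)$ vanishes on $Z$
form the largest sub-Hodge structure without a component of type $(gn,0)$.

b) The scheme $Z$ is finite if and only if $A$ has complex multiplication. In this
case it is the closed point underlying $x$.
\end{lemma}

\begin{proof}
a) The component of type $(gn,0)$ of $\alpha$ is zero if and only if $\theta(\alpha)$
vanishes at $x$. A rational subspace is a sub-Hodge structure if and only if it is
stable under the Mumford--Tate group, and then its common zero locus in $\Gr_\Q$ is
stable as well.

b) The Mumford--Tate group is connected, so it fixes $x$ and $\bar x$ if $Z$ is
finite. It then commutes with the Hodge cocharacter, hence it is a torus.
Conversely, if $A$ has complex multiplication, then $x$ is defined over $\bar\Q$ and
fixed by the Mumford--Tate group.
\end{proof}

The sub-Hodge structure in a) contains $N^1H^{gn}(A^n,\Q)$, and the generalized Hodge
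conjecture predicts that the two are equal \cite{Gr}.

\begin{proof}[Proof of Theorem \ref{cm}]
One implication is Proposition \ref{ordinary}. Conversely, if
$N^1H^{gn}(A^n,\Z/p)$ is a proper subgroup for all $n$, then $\Sigma_p(A)$ is not
empty by Theorem \ref{main}. By hypothesis, Lemma \ref{hodge} a) and Theorem
\ref{BK} a), every homogeneous element of $S$ which vanishes on $Z$ lies in the
kernel of $\rho$, and so in all $\mathfrak n_m$. Hence $\Sigma_p(A)\subseteq Z(\Q_p)$.

Let $(E,\Phi)$ be a CM type of $A$, so that $x$ is the sum of the eigenlines of $E$
indexed by $\Phi$. Since $Z(\Q_p)$ is not empty, there is an isomorphism
$\iota:\C\cong\bar\Q_p$ such that $\iota\Phi$ is stable under
$\operatorname{Gal}(\bar\Q_p/\Q_p)$. Thus for each place $v$ of $E$ above $p$, the
set $\iota\Phi$ contains all or none of the embeddings inducing $v$. By the formula
of Shimura and Taniyama \cite[Lemme 5]{Ta}, the slopes of the reduction of $A$ at
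$\iota$ are $0$ and $1$.
\end{proof}

Comparing Corollary \ref{bounded} with Lemma \ref{hodge} produces many unramified
classes which do not come from the cohomology of $A^n$.

\begin{cor}
Assume that $A$ does not have complex multiplication. Then for every prime $p$, the
dimension of the subgroup killed by $p$ in the cokernel of
$H^{gn}(A^n,\Z)\to H^{gn}_{\mathrm{nr}}(A^n,\Z)$ tends to infinity with $n$.
\end{cor}

\begin{proof}
The image of this map is $\rho(S_n)$. By Lemma \ref{hodge}, its rank is at least the
value at $n$ of the Hilbert function of $Z$, which tends to infinity. The image of
$\rho(S_n)/p$ in $\G_n/p$ has bounded dimension, and division by $p$ embeds the
kernel into $\G_n/\rho(S_n)$. The classes so obtained are unramified, because their
residues are torsion, hence zero by Theorem \ref{BK} a).
\end{proof}

\medskip\noindent{\bf Examples.}
1) Let $A$ be an abelian surface with multiplication by a quaternion algebra $D$
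over $\Q$ which is ramified at $p$. Then $T_pA\otimes\Q$ is a simple
$D\otimes\Q_p$-module, and Corollary \ref{bounded} b) applies.

\smallskip
2) Corollary \ref{bounded} b) also applies if $g$ is odd and $\End(A)\otimes\Q$
contains an imaginary quadratic field, with the same unit, in which $p$ does not
split. Indeed, every stable subspace of $T_pA\otimes\Q$ then has even dimension.

\smallskip
3) Let $E$ be an elliptic curve with transcendental $j$-invariant, and let $v,w$ be
a basis of $H^1(E,\Z)$. By Corollary \ref{fermat} and Theorem \ref{general},
$$\bigoplus_nH^n(E^n,\Z/p)/N^1\cong\F_p[v,w]/(v^pw-vw^p).$$
So $H^n(E^n,\Z/p)/N^1$ has dimension $\min\{n,p\}+1$ for all $n$, whereas
$H^n(E^n,\Q)/N^1$ has dimension $n+1$.

\end{document}
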